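\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ftheorem}{Theorem}
\renewcommand{\theftheorem}{\Alph{ftheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\Std}{Std}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ch}{ch}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\bG}{\mathbf G}
\newcommand{\g}{\mathfrak g}
\newcommand{\vv}{\mathsf v}
\newcommand{\cA}{\mathcal A}
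\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}

\title{Galois periods of unramified admissible modules\\ and equivariant extension algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E/F$ be an unramified quadratic extension of non-Archimedean local fields, and let $\bG$ be a quasi-split reductive $F$-group which splits over $E$. We identify the Iwahori-fixed Schwartz functions on the Galois symmetric space of $\bG$, completed at an infinitesimal character, with an equivariant $\Ext$-module on the Deligne--Langlands parameter space. We then compute the dimensions of the spaces of Galois periods, and of all their higher $\Ext$-analogues, summed over pure inner forms, for every Iwahori-spherical standard representation of $\bG(E)$. The answer is read off from the cohomology of the variety of lifts of the Langlands parameter. This establishes a precise form of Prasad's multiplicity conjecture for Iwahori-spherical representations, uniformly in all types.
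\end{abstract}

\section*{Introduction}
Let $F$ be a non-Archimedean local field whose residue field has $q$ elements, let $E$ be its unramified quadratic extension, and let $\bG$ be a quasi-split connected reductive $F$-group which splits over $E$. Write $G$ for the complex dual group and $\HH$ for the Hecke algebra of an Iwahori subgroup $I\subset\bG(E)$. An infinitesimal character of $\HH$ is given by a semisimple element $s\in G$. By Kazhdan--Lusztig \cite{KL} and Ginzburg \cite{CG}, the corresponding simple modules are governed by the orbits of the centralizer $G^s$ on
$$V_s:=\{x\in\g\mid \Ad(s)x=q^2x\}.$$
Kato \cite{Ka} showed that this geometry determines the whole module category. Namely, the completion $\widehat{\HH}_s$ is the completed equivariant extension algebra $R_s^\sharp$ of the Springer sheaf $\cL_s$ on $V_s$. This is the unramified $p$-adic form of a conjecture of Soergel on real groups (for which see \cite{BV}).

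Kato's theorem suggests that the $\HH$-modules arising in harmonic analysis should come from natural sheaves on $V_s$. We find this sheaf for the Galois symmetric space
$$X:=\{x\in\bG(E)\mid x\bar x=1\}=\bigsqcup_{\alpha}\bG(E)/\bG_\alpha(F).$$
Here $\alpha$ runs over $H^1(\mathrm{Gal}(E/F),\bG(E))$, and $\bG_\alpha$ is the corresponding pure inner form. Prasad \cite{Pr} attaches to this situation a quadratic character $\omega$ and a group $\bG^{op}$ with $L$-group $G\rtimes\langle\vartheta\rangle$ (see \S\ref{not}). The unramified parameters of $\bG^{op}$ whose base change to $E$ has infinitesimal character $s$ are the pairs $(\tau,x)$ with
$$\tau\in G\vartheta,\qquad \tau^2=s,\qquad x\in V_\tau:=\{x\in\g\mid\Ad(\tau)x=qx\}\subset V_s.$$
Put $\cS:=C_c^\infty(X)\otimes\omega$.

\begin{ftheorem}[= Theorem \ref{main}]\label{A}
There is an isomorphism of modules over $\widehat{\HH}_s\cong R_s^\sharp$
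$$\widehat{\cS^I}_s\cong\bigoplus_{\tau}\Ext^\sharp_{G^\tau}(\C_{V_\tau},\cL_s),$$
where $\tau$ runs over the $G^s$-conjugacy classes of square roots of $s$ in $G\vartheta$.
\end{ftheorem}

The irreducible quotients of $\cS$ are the contragredients of the representations which have an $\omega$-equivariant $\bG_\alpha(F)$-period. Theorem \ref{A} allows us to count these periods. Consider a parameter $\phi=(s,e)$ with $e\in V_s$, and its variety of lifts
$$\Lift(\phi):=\{\tau\in G\vartheta\mid\tau^2=s,\ \Ad(\tau)e=qe\}.$$
The component group $A_\phi$ of $\phi$ acts on its cohomology. We regrade cohomology by means of Deligne's weight filtration, setting $H^{[i]}:=\bigoplus_n\mathrm{gr}^W_{n+i}H^n$. Thus $H^{[0]}$ is the pure part.

\begin{ftheorem}[= Theorem \ref{mult} 1)]\label{B}
For every Iwahori-spherical standard representation $\Std(\phi,\rho)$ of $\bG(E)$ and every $i\ge0$, we have
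$$\sum_\alpha\dim\Ext^i_{\bG_\alpha(F)}(\Std(\phi,\rho),\omega)=\bigl[H^{[i]}(\Lift(\phi)):\rho\bigr].$$
\end{ftheorem}

This applies to all Iwahori-spherical members of generic $L$-packets, and in particular to all tempered Iwahori-spherical representations. A companion formula covers their Aubert duals. For square-integrable representations of semisimple groups, the case $i=0$ is the multiplicity formula conjectured by Prasad \cite{Pr}. For the other generic packets it gives the exact form of the ramification factors in his conjecture (Remark \ref{compare}). For the remaining irreducible representations, we obtain only an upper bound.

Earlier results on these multiplicities concern particular groups or particular representations. Generic representations of $GL_n(E)$ were treated by Matringe \cite{Ma} for $GL_n(F)$-periods, and by Feigon--Lapid--Offen \cite{FLO} and Beuzart-Plessis \cite{BP2} for unitary periods. Beuzart-Plessis \cite{BP1} settled the case of the Steinberg representation for all groups, and obtained results on stable combinations of discrete series. Beuzart-Plessis and Wan \cite{BW} studied discrete packets of classical groups. For Iwahori-spherical representations, Broussous \cite{Br} gave a criterion for distinction inside the Hecke algebra. To our knowledge, no formula in terms of Langlands parameters was available for general $\bG$, even for the discrete series. Theorem \ref{A} is in the spirit of the conjectures of \cite{BSV} and \cite{FGT}.

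The proof of Theorem \ref{A} has three steps. First, $\cS^I$ is the affine version of the Lusztig--Vogan module spanned by twisted involutions \cite{LV,Lu2}. Second, we realize this module as a twisted $K$-group of the Steinberg variety. For this we carry the construction of Lusztig and Vogan over to coherent sheaves, using Bezrukavnikov's theorem \cite{Be} to obtain a basis and the regular nilpotent element to fix all signs. (A related passage to the dual group at the spherical level is due to Lusztig--Yun \cite{LY1}.) Third, we follow Kato in passing to equivariant cohomology by a Chern character, which we take at square roots of the infinitesimal character. Theorem \ref{B} is then deduced by a parity argument.

\section{Notations}\label{not}
{\small
\begin{itemize}
\item $g\mapsto\bar g$ : the Galois conjugation of $\bG(E)$. We fix a Galois-stable pinning, with maximal torus $\mathbf T$, and take $I$ to be standard for it;
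\item $G\supset T$, $\g\supset\mathfrak t$, $\cB$, $W\ni w_0$ : the pinned dual group and its maximal torus, their Lie algebras, the flag variety, and the Weyl group with its longest element;
\item $\Lambda$ : the weight lattice of $T$. The line bundle $\cO(\lambda)$ on $\cB$ is ample for regular dominant $\lambda$;
\item $\widetilde W=W\ltimes\Lambda=I\backslash\bG(E)/I$, $S$, $\Omega$, $\ell$ : the extended affine Weyl group, its simple reflections, its elements of length zero, and its length function. We arrange that $\ell(yt_\lambda)=\ell(y)+\ell(t_\lambda)$ for $y\in W$ and $\lambda$ dominant;
\item $w_f$, $\det w$ : the image of $w\in\widetilde W$ in $W$, and its sign;
\item $w\mapsto w^*$ : the Galois action on $\widetilde W$. We put $w^\dagger:=(w^*)^{-1}$ and $\cJ:=\{w\mid w^\dagger=w\}$;
\item $d(w)$ $(w\in\cJ)$ : the multiplicity of the eigenvalue $-1$ of the involution $w_f\circ *$ of $\Lambda$;
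\item $\vartheta$ : the generator of a group of order two, acting on $G$ by the pinned automorphism with $\vartheta\lambda=-w_0\lambda^*$. We put $G^+:=G\rtimes\langle\vartheta\rangle$;
\item $\omega$ : the character of $\bG(E)$ with value $(-1)^{\ell(w)}\det w$ on $IwI$. It is the unramified character attached to the image of $-1$ under the principal homomorphism $SL_2\to G$, and it restricts to Prasad's character of $\bG_\alpha(F)$;
\item $\mu:Y=\{(x,\mathfrak b)\in\g\times\cB\mid x\in\mathfrak b\}\to\g$ and $Z:=Y\times_\g Y$;
\item $Z_y^\circ$, $Z_y$ $(y\in W)$ : the preimage in $Z$ of the $G$-orbit $O_y\subset\cB^2$, and its closure. It is a vector bundle over $O_y$, and $Z_1$ is the diagonal;
\item $\Gamma:=G\times\mathbb G_m\subset\Gamma^+:=G^+\times\mathbb G_m$. They act on $\g$ and $Y$ by $(g,z)x=z^{-2}\Ad(g)x$. On $Y^n$, the group $\Gamma$ acts diagonally, and $\gamma\in\Gamma^+\setminus\Gamma$ acts by
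$$\gamma(y_1,\dots,y_n)=(\gamma y_n,\dots,\gamma y_1);$$
\item $\vv$, $\varepsilon$ : the character $(g,z)\mapsto z$, and the nontrivial character of $\Gamma^+/\Gamma$;
\item $M^\gamma$ : the fixed locus of $\gamma$ in $M$;
\item $H^\bullet_K(C\mid M)$ : the $K$-equivariant cohomology of $M$ with support in $C$, with complex coefficients. The symbol $\sharp$ in place of $\bullet$ means the product over all degrees.
\end{itemize}}

\section{Statement of the results}

The algebra $\HH$ has a basis $\{T_w\}_{w\in\widetilde W}$. Its defining relations are $T_yT_w=T_{yw}$ when the lengths add, and $(T_r+1)(T_r-q^2)=0$ for $r\in S$. Its center is $\C[G]^G$. For a semisimple $s\in G$, a hat with subscript $s$ denotes completion at the corresponding maximal ideal.

Put $a:=(s,q)\in\Gamma$. Then $\g^a=V_s$ consists of nilpotent elements, so $Y^a$ is also the fixed locus of $a$ in the Springer resolution. Define
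$$\cL_s:=\mu_*\C_{Y^a},\qquad R_s:=\Ext^\bullet_{G^s}(\cL_s,\cL_s),\qquad M_\tau:=\Ext^\bullet_{G^\tau}(\C_{V_\tau},\cL_s),$$
where $\tau\in G\vartheta$ satisfies $\tau^2=s$. The Yoneda product makes $M_\tau$ an $R_s$-module.

\begin{theorem}\label{main}
There is an isomorphism of algebras $\Theta:\widehat\HH_s\to R_s^\sharp$ under which
$$\widehat{\cS^I}_s\cong\bigoplus_\tau M_\tau^\sharp .$$
The sum runs over the finitely many $G^s$-classes of $\tau\in G\vartheta$ with $\tau^2=s$.
\end{theorem}

The existence of an algebra isomorphism is Kato's theorem \cite{Ka}. We reconstruct it in \S\ref{chern}, since we need a particular normalization.

For $\phi=(s,e)$ with $e\in V_s$, let $C_\phi$ be the stabilizer of $e$ in $G^s$, let $A_\phi:=\pi_0(C_\phi)$, and let $\cB_\phi$ be the fiber of $Y^a$ over $e$. Let $\rho$ be an irreducible representation of $A_\phi$ which occurs in $H_\bullet(\cB_\phi)$. The standard representation $\Std(\phi,\rho)$ is the representation in the Iwahori block with
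$$\Std(\phi,\rho)^I=\Hom_{A_\phi}(\rho,H_\bullet(\cB_\phi)).$$
It has a unique irreducible quotient $\pi(\phi,\rho)$, and these quotients exhaust the irreducible Iwahori-spherical representations \cite{KL,CG,Re}. In our normalization the Steinberg representation has a regular $e$. We call $\phi$ \emph{generic} if the $G^s$-orbit of $e$ is open in $V_s$. Then $\Std(\phi,\rho)=\pi(\phi,\rho)$. Tempered parameters are generic. Put
$$\Lift^-(\phi):=\{\tau\in G\vartheta\mid\tau^2=s,\ \Ad(\tau)e=-qe\}.$$

\begin{theorem}\label{mult}
Let $i\ge0$.
\begin{enumerate}
\item[1)] For every $(\phi,\rho)$, we have
$$\sum_\alpha\dim\Ext^i_{\bG_\alpha(F)}(\Std(\phi,\rho),\omega)=\bigl[H^{[i]}(\Lift(\phi)):\rho\bigr].$$
\item[2)] If $\phi$ is generic and $\hat\pi$ is the Aubert dual of $\pi(\phi,\rho)$, then
$$\sum_\alpha\dim\Ext^i_{\bG_\alpha(F)}(\hat\pi,\omega)=\bigl[H^{[i]}(\Lift^-(\phi)):\rho\bigr].$$
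\end{enumerate}
\end{theorem}

The right hand sides can be computed by invariant theory. For a lift $\tau$, let $C_{\phi,\tau}$ be its stabilizer in $C_\phi$, and put $A_{\phi,\tau}:=\pi_0(C_{\phi,\tau})$. Let $P_\phi$ and $P_{\phi,\tau}$ be the equivariant cohomology rings of a point for the identity components $C_\phi^\circ$ and $C_{\phi,\tau}^\circ$. The Eilenberg--Moore spectral sequence degenerates by purity \cite{FW}, and gives
$$H^{[i]}(C_\phi^\circ/C^\circ_{\phi,\tau})=\Tor_i^{P_\phi}(P_{\phi,\tau},\C).$$
The variety $\Lift(\phi)$ is a finite union of open $C_\phi$-orbits (see $(\diamond)$ in \S\ref{chern}). Hence
\begin{equation}\label{tor}
\bigl[H^{[i]}(\Lift(\phi)):\rho\bigr]=\sum_{\tau\in\Lift(\phi)/C_\phi}\dim\Bigl(\rho\otimes\Tor_i^{P_\phi}(P_{\phi,\tau},\C)\Bigr)^{A_{\phi,\tau}},
\end{equation}
and likewise for $\Lift^-(\phi)$. Cohomology is defined over $\mathbb Q$, so these numbers do not change when $\rho$ is replaced by its dual. Taking $i=0$, we obtain the following.

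\begin{corollary}\label{cor}
Put $m(\phi,\rho):=\sum_\alpha\dim\Hom_{\bG_\alpha(F)}(\pi(\phi,\rho),\omega)$.
\begin{enumerate}
\item[1)] We have
$$m(\phi,\rho)\le\sum_{\tau\in\Lift(\phi)/C_\phi}\dim\bigl(\rho\otimes(P_{\phi,\tau}\otimes_{P_\phi}\C)\bigr)^{A_{\phi,\tau}},$$
with equality if $\phi$ is generic.
\item[2)] If $m(\phi,\rho)\neq0$, then $\phi$ is a base change from $\bG^{op}$. If $\phi$ is generic and is such a base change, then $m(\phi,1)\ne0$.
\item[3)] If $\bG$ is semisimple and $\pi(\phi,\rho)$ is square-integrable, then
$$m(\phi,\rho)=\sum_{\tau\in\Lift(\phi)/C_\phi}\dim\rho^{A_{\phi,\tau}}.$$
\end{enumerate}
\end{corollary}

For 3), note that $C_\phi$ contains no nontrivial torus in this case \cite{KL}, so that $P_{\phi,\tau}=\C$.

\begin{remark}\label{compare}
Prasad's conjecture expresses $m(\phi,\rho)$, for generic $\phi$, as the sum of the numbers $\dim\rho^{A_{\phi,\tau}}$ weighted by factors which measure the ramification of base change. When $C_\phi$ and the $C_{\phi,\tau}$ are connected, the dimension of $P_{\phi,\tau}\otimes_{P_\phi}\C$ is the local degree of base change, and Corollary \ref{cor} 1) has exactly this shape. In general the action of $A_{\phi,\tau}$ on this ring enters the formula.
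\end{remark}

\begin{example}
Let $\bG$ be of type $E_8$. Then $\omega=1$ and there is only one $\alpha$. Let $e$ be in the orbit $E_8(a_7)$, with Jacobson--Morozov cocharacter $h$, and let $s=h(q)$. We have $C_\phi=\mathfrak S_5$ and $\Lift(\phi)=\{h(\sqrt q)c\vartheta\mid c\in\mathfrak S_5,\ c^2=1\}$. Decomposing this permutation representation, we find that the discrete series attached to the partitions $5$, $41$, $32$, $311$, $221$, $2111$ have spaces of $\bG(F)$-invariant linear forms of dimensions $3$, $2$, $2$, $0$, $1$, $0$.
\end{example}

\section{Twisted involutions}

The computation in this section is the $p$-adic version of that of Lusztig--Vogan \cite{LV}. Put $X_w:=X\cap IwI$. The group $\bG(E)$ acts on $X$ by $g\cdot x=gx\bar g^{-1}$. Recall that if $w\in\cJ$, $r\in S$ and $rw\neq wr^*$, then $\ell(rwr^*)=\ell(w)\pm2$. If $rw=wr^*>w$, then $w\circ*$ fixes the simple affine root of $r$, and so $d(rw)=d(w)+1$.

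\begin{lemma}\label{LV}
The $\HH$-module $\cS^I$ has a basis $\{c_w\}_{w\in\cJ}$ such that, for $\gamma\in\Omega$ and for $r\in S$ with $rw>w$,
\begin{equation}\label{rel}
T_\gamma c_w=\det(\gamma)\,c_{\gamma w\gamma^\dagger},\qquad
T_rc_w=\begin{cases}-c_{rwr^*}&(rw\ne wr^*),\\ q\,c_w-(q+1)\,c_{rw}&(rw=wr^*).\end{cases}
\end{equation}
Every $\HH$-module with such a basis is isomorphic to $\cS^I$.
\end{lemma}

\begin{proof}
Clearly $X_w=\emptyset$ unless $w\in\cJ$. Let $w\in\cJ$. The involution $t\mapsto w(\bar t)$ defines an unramified torus over $F$, so its Tate cohomology on the maximal compact subgroup of $\mathbf T(E)$ vanishes. Therefore $w$ has a representative $\dot w\in X$. Put $\theta(g):=\dot w\bar g\dot w^{-1}$. The $I$-orbits on $X_w$ inject into $H^1(\langle\theta\rangle,I\cap\dot wI\dot w^{-1})$. This set is trivial by Lang's theorem, because $I\cap\dot wI\dot w^{-1}$ comes from a smooth group scheme with connected special fiber. Thus $X_w$ is a single orbit, and the characteristic functions $1_w$ form a basis of $C_c^\infty(X)^I$.

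We have $T_\gamma1_w=1_{\gamma w\gamma^\dagger}$. Let $rw>w$. If $rw\neq wr^*$, then additivity of lengths gives $T_r1_w=1_{rwr^*}$. Suppose that $rw=wr^*$, and let $P:=I\cup IrI$. The two affine root subgroups attached to $r$ generate a subgroup $L$ which is transitive on $P/I\cong\mathbb P^1(\mathbb F_{q^2})$. The involution $\theta$ preserves $L$ and $L\cap I$, and defines an $\mathbb F_q$-structure on this projective line. For $g\in L$, the point $g^{-1}\cdot\dot w=g^{-1}\theta(g)\dot w$ lies in $X_w$ if $gI$ is rational, and in $X_{rw}$ otherwise. So the $P$-invariant function $(T_r+1)1_w$ equals $(q+1)(1_w+1_{rw})$. Now
$$c_w:=(\sqrt{-1})^{\ell(w)+d(w)}\,1_w\otimes1$$
satisfies (\ref{rel}).

Finally, let $w'\in\cJ$ and $rw'<w'$. By (\ref{rel}), $c_{w'}$ is a linear combination of $c_w$ and $T_rc_w$ for some $w$ with $rw>w$. Hence the quadratic relation determines $T_rc_{w'}$. This proves the last assertion.
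\end{proof}

\section{Convolution and the twisted $K$-group}\label{conv}

Put $\cD:=D^b\Coh^\Gamma(Z)$ and $\cD^+:=D^b\Coh^{\Gamma^+}(Z)$. All functors are derived. The category $\cD$ is monoidal under the convolution $\star$. Pullback by $\vartheta\in\Gamma^+$ is an involution $\sigma$ of $\cD$ which reverses $\star$. We use the following known result.

\begin{theorem}[Bezrukavnikov--Riche \cite{BR}, Bezrukavnikov \cite{Be}]\label{known}
There are invertible objects $\cT_w\in\cD$ $(w\in\widetilde W)$ with the following properties.
\begin{enumerate}
\item[1)] $\cT_y\star\cT_w\cong\cT_{yw}$ if $\ell(yw)=\ell(y)+\ell(w)$. Moreover, $\cT_y=\cO_{Z_y}$ for $y\in W$, and $\cT_{t_\lambda}=\vv^{\ell(t_\lambda)}\cO_{Z_1}(\lambda)$ for dominant $\lambda$.
\item[2)] For $r\in S$, there is a morphism $\vv^2\cT_1\to\cT_r\star\cT_r$ whose cone is isomorphic to the cone of a morphism $\vv^2\cT_r\to\cT_r$.
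\item[3)] In $D^b\Coh^G(Z)$, we have $\Ext^\bullet(\cT_y,\cT_w)=0$ if $y\neq w$ and $\ell(y)\le\ell(w)$. We have $\Ext^\bullet(\cT_w,\cT_w)=\C[\mathfrak t]$, in cohomological degree zero, with linear functions of $\mathbb G_m$-weight two.
\end{enumerate}
\end{theorem}

We indicate how to extract this from the references. Part 1) is the affine braid group action of \cite{BR}, rescaled by $\vv^{\ell(w)}$. One may pass to a finite central cover of $G$ here, since this replaces $\cD$ by a category containing it as a direct summand. For $r\in W$, part 2) follows by convolving $\cT_r$ with the two exact sequences
$$0\to\vv^2\cT_1\to\cO_{Z_1\cup Z_r}\to\cT_r\to0,\qquad 0\to\vv^2\cT_r^{-1}\to\cO_{Z_1\cup Z_r}\to\cT_1\to0$$
of \cite{BR}. The other simple reflections are conjugate to these in the extended braid group of a cover \cite[Lemma 2.1.1]{BM}. The monoidal equivalence of \cite[Theorem 1]{Be} matches the completions of the $\cT_w$ along the nilpotent cone with the free-monodromic costandard sheaves on the affine flag variety, for which 3) is standard. The completion can be removed because each $\Ext$-group is a finitely generated graded $\C[\mathfrak t]$-module.

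Put $\cA_w:=\cT_w\star\cT_{w_0}$. We define the twisted $K$-group and its specialization by
$$\cK:=\bigl(\C\otimes K^{\Gamma^+}(Z)\bigr)/(1+\varepsilon),\qquad\cK_q:=\cK/(\vv-\sqrt q).$$
Objects induced from $\Gamma$ have class zero in $\cK$.

\begin{lemma}\label{basis}
\begin{enumerate}
\item[1)] We have $\cT_{w_0}\star\sigma\cT_w\cong\cT_{w^\dagger}\star\cT_{w_0}$. In particular $\sigma\cA_w\cong\cA_{w^\dagger}$.
\item[2)] The map $T_w\mapsto\det(w)[\cT_w]$ is an isomorphism of algebras $\HH\to(\C\otimes K^\Gamma(Z))/(\vv-q)$.
\item[3)] For $w\in\cJ$, the object $\cA_w$ has exactly two lifts to $\cD^+$. Their classes in $\cK$ are $\pm a_w$, and the $a_w$ form a basis of $\cK$ over $\C[\vv^{\pm1}]$. If an object of $\cD^+$ lies, as an object of $\cD$, in the triangulated subcategory generated by the $\vv^k\cA_w$ $(k\in\Z)$, then its class is a multiple of $a_w$.
\end{enumerate}
\end{lemma}

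\begin{proof}
1) The assertion compares two anti-homomorphisms on the extended braid group, so it is enough to check it on generators. For $r\in S\cap W$, we have $\sigma\cT_r=\cT_{\vartheta r}$, and conjugation by $\cT_{w_0}$ takes this to $\cT_{r^*}$. For dominant $\lambda$, we have $\sigma\cT_{t_\lambda}=\cT_{t_{\vartheta\lambda}}$. Moreover $w_0t_{\vartheta\lambda}=t_{-\lambda^*}w_0$, and the lengths add on both sides.

2) Order the objects $\vv^k\cT_w$ first by $\ell(w)$ and then by $k$. By Theorem \ref{known} 3) they form an exceptional collection, in which distinct objects with the same $(\ell(w),k)$ are orthogonal in both directions. In particular, the triangulated subcategory that they generate is thick. By Theorem \ref{known} 1) and 2), it is stable under convolution with all $\cT_w^{\pm1}$. So it contains every $\vv^k\cO_{Z_y}(\lambda)$. These sheaves generate $\cD$ by d\'evissage, since $Z_y^\circ$ is a vector bundle over a homogeneous space with connected solvable stabilizers. Hence the collection is full, and the $[\cT_w]$ form a $\Z[\vv^{\pm1}]$-basis of $K^\Gamma(Z)$. Theorem \ref{known} 2) gives $[\cT_r]^2=\vv^2+(1-\vv^2)[\cT_r]$, which is the quadratic relation for $-[\cT_r]$.

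3) The $\vv^k\cA_w$ also form a full exceptional collection, and $\sigma$ permutes them preserving $(\ell(w),k)$. The $\Ext$-groups in $\cD^+$ are the $\Gamma^+/\Gamma$-invariants of those in $\cD$. If $w\notin\cJ$, then $\Ind\cA_w\cong\Ind\cA_{w^\dagger}$ is therefore exceptional. If $w\in\cJ$, then $\mathrm{End}(\Ind\cA_w)\cong\C[\Z/2]$. So $\Ind\cA_w$ is the sum of two orthogonal exceptional lifts of $\cA_w$, which differ by $\varepsilon$. Every object of $\cD^+$ is a summand of the induction of its restriction. Hence there are no other lifts, and the objects just listed, twisted by the $\vv^k$, form a full exceptional collection of $\cD^+$. The assertions follow.
\end{proof}

For $\cE\in\cD$ and $\cM\in\cD^+$, the symmetry of the tensor product makes $\cE\boxtimes\cM\boxtimes\sigma\cE$ a $\Gamma^+$-equivariant complex on $Z^3\subset Y^6$. Restrict it to the derived fiber product $Y\times_\g Y\times_\g Y\times_\g Y$ and push it forward to $Z$ along the two outer factors. This gives an object
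$$\cE\bullet\cM\in\cD^+\qquad\text{which lifts}\qquad\cE\star\cM\star\sigma\cE .$$
The functor $\cE\bullet-$ induces a $\C[\vv^{\pm1}]$-linear operator on $\cK$. As a complex on $Y^2$, we have
\begin{equation}\label{bullet}
\cE\bullet\cM=p_{14*}\bigl(N(\cE)\otimes p_{23}^*\cM\bigr),\qquad N(\cE):=p_{12}^*\cE\otimes\vartheta^*p_{12}^*\cE,
\end{equation}
where the $p_{ij}:Y^4\to Y^2$ are the projections.

By taking characters, $\cK$ is a module over the ring of class functions on $G\vartheta$. We make it a $\C[G]^G$-module by pulling back along $\tau\mapsto\tau^2$. For a representation $U$ of $G$, the trace of $\tau$ on $U\otimes\vartheta^*U$, where $\tau$ exchanges the factors, is $\mathrm{tr}(\tau^2,U)$. So the character of $U$ acts as $(U\otimes\cO_{Z_1})\bullet-$.

\section{Chern characters at square roots}\label{chern}

Let a linear algebraic group act on a smooth quasi-projective variety $M$. Let $\gamma$ be a semisimple element, and $K$ a closed subgroup commuting with $\gamma$. Let $\cE$ be a bounded complex of equivariant vector bundles, exact outside a closed invariant subset $C$. On $M^\gamma$ it splits into eigencomplexes $\cE_c$ of $\gamma$. Put
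$$\ch_\gamma(\cE):=\sum_cc\cdot\ch^K(\cE_c)\in H^\sharp_K(C^\gamma\mid M^\gamma).$$
This is multiplicative and commutes with pullback. Define an invertible class on $M^\gamma$ by
$$\kappa_\gamma(M):=\prod_{c=1}\frac{\xi}{1-e^{-\xi}}\prod_{c\ne1}\frac1{1-c^{-1}e^{-\xi}},$$
where $\xi$ runs over the equivariant Chern roots of the $c$-eigenbundle of $TM$. We use the Lefschetz--Riemann--Roch theorem (\cite{BFQ}, \cite[\S5.11]{CG}), applied to approximations of the Borel construction as in \cite{Ka}. It says that $\cE\mapsto\ch_\gamma(\cE)\kappa_\gamma(M)$ commutes with pushforward along maps which are proper on the support. We also use the following standard consequence of a tangent space computation.
\begin{itemize}
\item[$(\diamond)$] If a semisimple element $\gamma$ acts compatibly on a linear algebraic group $L$ and on a homogeneous space $O$ of $L$, then $O^\gamma$ is a finite union of open $L^\gamma$-orbits.
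\end{itemize}
The same computation shows that the orbits of $L$, acting by conjugation on a set $\{\tau\in L\tau_0\mid\tau^2=\tau_0^2\}$, are open. Here $\tau_0$ normalizes $L$ and $\tau_0^2$ centralizes it.

Fix $s$ and $a=(s,q)$. For a square root $\tau\in G\vartheta$ of $s$, put $b:=(\tau,\sqrt q)\in\Gamma^+$, so that $b^2=a$. The fixed points of $b$ on $Y^2$ are the pairs $(y,by)$ with $y\in Y^a$. Thus
$$(Y^2)^b\cong Y^a,\qquad Z^b\cong Y^a\cap\mu^{-1}(V_\tau).$$
By the equivariant version of \cite[\S8.6]{CG}, we have
$$R_s=H^\bullet_{G^s}(Z^a\mid Y^a\times Y^a),\qquad M_\tau=H^\bullet_{G^\tau}(Z^b\mid Y^a),$$
up to shifts of degree on the components, and the Yoneda products are given by convolution.

Let $\Psi$ be the operator which multiplies $H^{2k}$ by $2^k$. Let $\kappa$ be the class on $Y^a$ which equals $2^{-m}\Psi\kappa_a(Y)$ on each component of dimension $m$. Using $K=G^s$ for $a$, we define
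$$\Theta(\cE):=\Psi\ch_a(\cE)\cdot(1\boxtimes\kappa)\in R_s^\sharp\qquad(\cE\in\cD).$$
By Lefschetz--Riemann--Roch, $\cE\mapsto\ch_a(\cE)(1\boxtimes\kappa_a(Y))$ respects convolution. The map $\Theta$ is its composite with multiplication by $2^{k-m}$ in degree $2k$, where $m$ is the dimension of the second factor. The latter is an algebra automorphism. So $\Theta$ defines an algebra homomorphism $\HH\to R_s^\sharp$ by Lemma \ref{basis} 2).

Using $K=G^\tau$ for $b$, we get a map $\ch_b:\cK_q\to M_\tau^\sharp$, since $\varepsilon(b)=-1$ and $\vv(b)=\sqrt q$.

\begin{lemma}\label{compat}
We have $\ch_b(\cE\bullet\cM)=\Theta(\cE)\cdot\ch_b(\cM)$.
\end{lemma}

\begin{proof}
The projection $p_{12}$ identifies $(Y^4)^b$ with $Y^a\times Y^a$. On this locus $N(\cE)$ is $\cE\otimes\cE$, and $b$ acts by the exchange of the factors composed with $a\otimes1$.

For eigenvalues $c\ne c'$ of $a$, the complex $(\cE_c\otimes\cE_{c'})\oplus(\cE_{c'}\otimes\cE_c)$ splits into two isomorphic eigencomplexes of $b$, with eigenvalues $\pm\sqrt{cc'}$. It contributes nothing to $\ch_b$. The complex $\cE_c\otimes\cE_c$ contributes $c$ times the Chern character of its symmetric part minus its antisymmetric part. This difference is the Adams operation $\psi^2\cE_c$ in relative $K$-theory \cite{At}. Hence
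$$\ch_bN(\cE)=\Psi\ch_a(\cE).$$

Next consider the tangent bundle of $Y^2$ along $(Y^2)^b\cong Y^a$. A Chern root $\xi$ of $TY$ with $a$-eigenvalue $c$ gives two Chern roots equal to $\xi$, with $b$-eigenvalues $\pm\sqrt c$. Their joint contribution to $\kappa_b(Y^2)$ is $(1-c^{-1}e^{-2\xi})^{-1}$ if $c\ne1$, and $\xi/(1-e^{-2\xi})$ if $c=1$. Therefore $\kappa_b(Y^2)=\kappa$. It remains to apply Lefschetz--Riemann--Roch to (\ref{bullet}), since the fiber of $p_{14}$ is $Y^2$.
\end{proof}

\begin{proposition}\label{bij}
The $\C[G]^G$-module $\cK_q$ is finitely generated. The maps $\Theta$ and $\ch_b$ induce isomorphisms
$$\widehat\HH_s\cong R_s^\sharp,\qquad(\widehat{\cK_q})_s\cong\bigoplus_\tau M_\tau^\sharp.$$
\end{proposition}

\begin{proof}
Filter $Z$ by the closed $\Gamma^+$-stable subsets $\bigcup_{\ell(y)\le k}Z_y^\circ$. We first treat the strata. If $\vartheta(y)\ne y^{-1}$, then $\vartheta$ exchanges $Z_y^\circ$ with another stratum. Their union has zero twisted $K$-group and no $b$-fixed point.

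Suppose that $\vartheta(y)=y^{-1}$. The stabilizer in $G^+$ of the base point of $O_y$ is the semidirect product of a unipotent group and $T\cup T\dot y\vartheta$. By the Thom isomorphism, the twisted $K$-group of $Z_y^\circ$ at $\vv=\sqrt q$ is the coordinate ring of
$$Q_y:=\{T\text{-conjugacy classes in }T\dot y\vartheta\}.$$
This is a torsor under the torus $T/(1-y\vartheta)T$. Squaring is a finite map $Q_y\to T$. So $\C[Q_y]$ is finite over $\C[G]^G$. Its completion at $s$ is the product of the completed local rings at those points of $Q_y$ whose square is conjugate to $s$.

A semisimple element of the above stabilizer is conjugate, under the unipotent radical, to its projection to $T\cup T\dot y\vartheta$. Hence the points just described classify the $G$-conjugacy classes of pairs $(\tau,p)$ such that $\tau^2$ is conjugate to $s$ and $p\in O_y^\tau$. Equivalently, they classify the $G^\tau$-orbits on $O_y^\tau$, where $\tau$ runs over the $G^s$-classes of square roots of $s$. These orbits are open by $(\diamond)$, and $(Z_y^\circ)^b$ is a vector bundle over each of them.

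The stabilizer of a point of such an orbit has reductive part conjugate to $T^{y\vartheta}$. So the orbit contributes a free module of rank one over $\C[[\mathfrak t^{y\vartheta}]]$ to the completed equivariant cohomology with support in the stratum. By Lefschetz--Riemann--Roch for the embedding of the stratum, the corresponding component of $\ch_b$ is the Taylor expansion
$$f\longmapsto f(\tau\exp\xi)\qquad(f\in\C[Q_y],\ \xi\in\mathfrak t^{y\vartheta}),$$
multiplied by a unit. Here we have conjugated $\tau$ into $T\dot y\vartheta$. Since $\mathfrak t^{y\vartheta}$ is the tangent space of $Q_y$, we get an isomorphism on completions for each stratum.

All these cohomology groups are even, so the long exact sequences of the filtration break into short exact sequences. The localization sequences of twisted $K$-groups are right exact. This gives finite generation, and the sequences remain right exact after completion. The second isomorphism follows by induction on $k$ and the five lemma. The first is proved in the same way, with $T$ in place of $Q_y$ for every $y\in W$, and with the $G^s$-orbits on $O_y^s$.
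\end{proof}

\begin{corollary}\label{module}
The operators $T_w:=\det(w)\,\cT_w\bullet-$ make $\cK_q$ an $\HH$-module, whose completion at $s$ is $\bigoplus_\tau M_\tau^\sharp$.
\end{corollary}

\begin{proof}
A finitely generated $\C[G]^G$-module embeds into the product of its completions. Now apply Lemma \ref{compat} and Proposition \ref{bij}.
\end{proof}

\section{Proof of Theorem \ref{main}}

By Lemma \ref{LV} and Corollary \ref{module}, it remains to find a basis of $\cK_q$ which satisfies (\ref{rel}). We first compute the action up to signs. Put $u:=\vv^2$.

\begin{lemma}\label{signs}
Let $w\in\cJ$, $\gamma\in\Omega$, and $r\in S$ with $rw>w$. In $\cK$ we have $\cT_\gamma\bullet a_w=\pm a_{\gamma w\gamma^\dagger}$ and
$$\cT_r\bullet a_w=\begin{cases}\pm a_{rwr^*}&(rw\neq wr^*),\\ \eta\,u\,a_w+c\,a_{rw}&(rw=wr^*),\end{cases}$$
for some $\eta\in\{\pm1\}$ and $c\in\C[\vv^{\pm1}]$.
\end{lemma}

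\begin{proof}
Let $\widetilde\cA_w$ be a lift of $\cA_w$. By Lemma \ref{basis} 1), the object $\cT_y\bullet\widetilde\cA_w$ lifts $\cT_y\star\cT_w\star\cT_{y^\dagger}\star\cT_{w_0}$. This gives the first two formulas.

If $rw=wr^*$, then $\cT_r\bullet\widetilde\cA_w$ lifts $\cT_r\star\cT_r\star\cA_w$. By Theorem \ref{known} 2), this object receives a morphism from $u\cA_w$ whose cone is generated by twists of $\cA_{rw}$. By Theorem \ref{known} 3), this morphism spans the space of all such morphisms. So it is $\Gamma^+$-equivariant for one of the two lifts of $u\cA_w$. Apply Lemma \ref{basis} 3) to its cone.
\end{proof}

To determine the signs, we construct a linear form on $\cK$. Let $e_0$ be the regular nilpotent element of the pinning, and let $y_0$ be the unique point of $Y$ above it. Let $h:\mathbb G_m\to T$ be its Jacobson--Morozov cocharacter. Both $e_0$ and $h$ are fixed by $\vartheta$. Thus $\beta_z:=(h(z)\vartheta,z)\in\Gamma^+$ fixes $e_0$. For $\cM\in\cD^+$, let $f(\cM)\in\C[\vv^{\pm1}]$ be the function
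$$z\longmapsto\text{the alternating trace of $\beta_z$ on the derived fiber at $e_0$ of the direct image of $\cM$ on $\g$}.$$
This defines a $\C[\vv^{\pm1}]$-linear form on $\cK$. For $w\in\cJ$, put
$$\delta_w(u):=\det(1+u\,w_f\circ*)=(1+u)^{\dim T-d(w)}(1-u)^{d(w)}.$$

\begin{lemma}\label{form}
We have $f(\cT_y\bullet\cM)=f(\cM)$ for all $y\in\widetilde W$. Moreover, $f(a_w)=\pm p(u)/\delta_w(u)$ for a nonzero polynomial $p$ which is independent of $w$.
\end{lemma}

\begin{proof}
Over the regular locus we have $Y^{reg}=\g^{reg}\times_{\mathfrak t/W}\mathfrak t$, on which $W$ acts. The restriction of $\cT_y$ to this locus is a line bundle on the graph of $y_f$, and $(h(z),z)$ acts trivially on its fiber at $(y_0,y_0)$. Indeed, these properties are stable under convolution and inverses, and they are clear for $y\in W$. For dominant translations they hold because the fiber of $\cO(\lambda)$ at $y_0$ has $h$-weight $-\ell(t_\lambda)$.

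Consequently, over the regular locus, $\cT_y\bullet\cM$ is obtained from $\cM$ in two steps. We transport it by a $\Gamma^+$-equivariant automorphism of $Z^{reg}$ over $\g^{reg}$, and we tensor it with a line bundle of the form $\mathcal N\boxtimes\vartheta^*\mathcal N$. The element $\beta_z$ acts on the fiber of this bundle at $(y_0,y_0)$ by the scalar by which $\beta_z^2=(h(z^2),z^2)$ acts on $\mathcal N_{y_0}$. This scalar is $1$. The derived restriction of $\cM$ over $e_0$ has cohomology of finite length, supported at $(y_0,y_0)$. Filtering it by powers of the maximal ideal, we see that the trace is unchanged.

Now take for $\cM$ a lift of $\cA_w$. It is a line bundle on the graph of $w_fw_0$, and $Y^{reg}$ is flat over $\g^{reg}$. So the fiber at $e_0$ is the coinvariant algebra $\C[\mathfrak t]\otimes_{\C[\mathfrak t]^W}\C$, tensored with a line on which $\beta_z$ acts by a constant sign. On linear functions, $\beta_z$ acts as $z^2$ times an involution conjugate to $w_fw_0\vartheta=-w_f\circ*$. Its trace on $\C[\mathfrak t]$ is thus $1/\delta_w(z^2)$. Its trace on $\C[\mathfrak t]^W$ has the form $1/p(z^2)$, independently of $w$. The formula follows because $\C[\mathfrak t]$ is free over $\C[\mathfrak t]^W$.
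\end{proof}

Choose the lifts so that $f(a_w)=p(u)/\delta_w(u)$ for all $w$, and apply $f$ to the formulas of Lemma \ref{signs}. The first two signs are $+$, because $d$ is invariant under twisted conjugation. In the last case we have $d(rw)=d(w)+1$, so
$$1=\eta u+c\,\frac{1+u}{1-u},\qquad\text{that is,}\qquad c=\frac{(1-\eta u)(1-u)}{1+u}.$$
Since $c$ is a Laurent polynomial, we must have $\eta=-1$ and $c=1-u$.

Specialize to $u=q$ and put $c_w:=\delta_w(q)a_w$. These elements form a basis of $\cK_q$. Recall that $T_w$ acts as $\det(w)\,\cT_w\bullet-$. We obtain $T_\gamma c_w=\det(\gamma)c_{\gamma w\gamma^\dagger}$, and $T_rc_w=-c_{rwr^*}$ if $rw\ne wr^*$. If $rw=wr^*$, we obtain
$$T_rc_w=q\,c_w-(1-q)\delta_w(q)\,a_{rw}=q\,c_w-(q+1)\,c_{rw}.$$
These are the relations (\ref{rel}). Therefore $\cS^I\cong\cK_q$, and Theorem \ref{main} is proved. \qed

\section{Proof of Theorem \ref{mult}}

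Fix $s$, and write $R=R_s$, $\cL=\cL_s$ and $D=D^b_{G^s}(V_s)$. There are finitely many $G^s$-orbits on $V_s$. We call an irreducible equivariant local system on an orbit \emph{principal} if its intersection complex occurs in $\cL$ up to shift. We use two known facts.

\begin{theorem}\label{facts}
\begin{enumerate}
\item[1)] {\rm(\cite{KL,DLP,Re})} The cohomology of each $\cB_\phi$ vanishes in odd degrees. The irreducible representations of $A_\phi$ which occur in it are exactly the principal ones.
\item[2)] {\rm(Decomposition by cuspidal supports; see \cite{So}, and \cite{Lu1,LY2})} The category $D$ is the orthogonal direct sum of the triangulated subcategories generated by the principal and by the non-principal intersection complexes.
\end{enumerate}
\end{theorem}

Let $\cF^{pr}$ denote the principal summand of $\cF\in D$, and put $\mathsf E(\cF):=\Ext^\bullet_{G^s}(\cF,\cL)$. Let $j$ be the inclusion of an orbit, and $\rho$ an irreducible local system on it. Then $j_!\rho$ is indecomposable, so it lies in the same summand of $D$ as the intersection complex of $\rho$. Call $\cF$ \emph{even} if its stalks vanish in odd degrees. For $\phi=(s,e)$, with $i_e$ the inclusion of the point $e$, put
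$$\nabla_e:=H^\bullet(i_e^*\cL)=H^\bullet(\cB_\phi),\qquad\Delta_e:=H^\bullet_{C_\phi^\circ}(i_e^!\cL).$$
Both are $R$-modules. By Theorem \ref{facts} 1), $\Delta_e$ is concentrated in even degrees and is free over $P_\phi$. Up to an even shift, it is $\mathsf E(j_!\C[A_\phi])$, where $j$ is the inclusion of the orbit of $e$.

\begin{lemma}\label{parity}
If $\cF$ is even, then $\Ext_R^{i}(\mathsf E(\cF),\nabla_e)=0$ for $i>0$, and the natural map
$$H^\bullet(i_e^*\cF^{pr})\longrightarrow\Hom_R(\mathsf E(\cF),\nabla_e)$$
is bijective.
\end{lemma}

\begin{proof}
An even complex is a successive extension of even shifts of sheaves $j_!\rho$. Hence $\mathsf E(\cF)$ is concentrated in even degrees. So a distinguished triangle $\cF_1\to\cF_2\to\cF_3$ of even complexes yields short exact sequences under both $\mathsf E$ and $H^\bullet(i_e^*(-)^{pr})$. By the long exact sequence of $\Ext_R(-,\nabla_e)$, the assertion for $\cF_1$ and $\cF_3$ implies it for $\cF_2$. Likewise the assertion for $\cF_2$ and $\cF_3$ implies it for $\cF_1$.

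It is thus enough to treat $\cF=j_!\rho$, and we argue by induction on the dimension of the orbit $O$. If $\rho$ is not principal, then $\cF^{pr}=0$ and $\mathsf E(\cF)=0$. Otherwise, some even shift $\mathcal P$ of a summand of $\cL$ is supported on $\overline O$ and restricts to $\rho$ on $O$. The assertion holds for $\mathcal P$, because $\mathsf E(\cL)=R$. It holds for the restriction of $\mathcal P$ to $\overline O\setminus O$ by induction. Now use the triangle $j_!\rho\to\mathcal P\to\mathcal P|_{\overline O\setminus O}$.
\end{proof}

\begin{proposition}\label{ext}
Let $\rho$ be a principal representation of $A_\phi$, and put $N:=\Hom_{A_\phi}(\rho^*,\nabla_e)$. Then
$$\dim\Ext^i_R\Bigl(\bigoplus_\tau M_\tau,N\Bigr)=\bigl[H^{[i]}(\Lift(\phi)):\rho\bigr].$$
The same holds with $\Lift^-(\phi)$, if $V_\tau$ is replaced by $V_\tau^-:=\{x\mid\Ad(\tau)x=-qx\}$ in the definition of $M_\tau$.
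\end{proposition}

\begin{proof}
By Lemma \ref{parity}, $\Ext^i_R(\Delta_{e'},N)$ vanishes unless $i=0$ and $e'$ is conjugate to $e$. Moreover, $\Hom_R(\Delta_e,N)$ is the representation $\rho$ of $A_\phi$, up to a duality which does not affect (\ref{tor}). It lives in a single degree, so $P_\phi$ acts on it through the augmentation.

Filter $V_s$ by closed unions of $G^s$-orbits, adding one orbit $O$ at a time. By $(\diamond)$, $O\cap V_\tau$ is a finite union of open $G^\tau$-orbits. As $\tau$ varies over the $G^s$-classes of square roots of $s$, these orbits correspond to $\Lift(\phi')/C_{\phi'}$, where $\phi'=(s,e')$ and $e'\in O$. The orbit corresponding to $\tau$ contributes, up to an even shift,
$$H^\bullet_{C_{\phi',\tau}}(i_{e'}^!\cL)=\bigl(P_{\phi',\tau}\otimes_{P_{\phi'}}\Delta_{e'}\bigr)^{A_{\phi',\tau}}.$$
These modules are even. Hence they are the subquotients of a filtration of the $R$-module $\bigoplus_\tau M_\tau$.

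Choose an $A_{\phi',\tau}$-equivariant finite free resolution of $P_{\phi',\tau}$ over $P_{\phi'}$, and tensor it with the free module $\Delta_{e'}$. By the first paragraph, the subquotients with $e\notin O$ have no $\Ext$ into $N$ in any degree. The subquotient attached to the orbit of $e$ is a direct sum over $\Lift(\phi)/C_\phi$, and it gives
$$\Ext^i_R\Bigl(\bigoplus_\tau M_\tau,N\Bigr)\cong\bigoplus_{\tau\in\Lift(\phi)/C_\phi}\Hom_{A_{\phi,\tau}}\Bigl(\Tor_i^{P_\phi}(P_{\phi,\tau},\C),\ \Hom_R(\Delta_e,N)\Bigr).$$
Now apply (\ref{tor}). The argument for $V_\tau^-$ is identical.
\end{proof}

We return to the $p$-adic group. Let $\pi$ be a representation of finite length in the Iwahori block. The smooth dual of $\cS$ is $\bigoplus_\alpha\Ind_{\bG_\alpha(F)}^{\bG(E)}\omega$. By Shapiro's lemma, smooth duality and the Bernstein decomposition,
$$\bigoplus_\alpha\Ext^i_{\bG_\alpha(F)}(\pi,\omega)\cong\Ext^i_{\bG(E)}(\cS,\pi^\vee)\cong\Ext^i_\HH(\cS^I,(\pi^\vee)^I).$$
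The module $(\pi^\vee)^I$ is the dual of $\pi^I$ with respect to the anti-involution $T_w\mapsto T_{w^{-1}}$. Let $(\pi^I)^{t}$ be the dual with respect to the anti-involution which exchanges the two factors of $Z$. By Lemma \ref{basis} 1), the two anti-involutions differ by an inner automorphism and by the automorphisms $*$ and $\vartheta$ of $\HH$. The last two preserve the relations (\ref{rel}), so twisting by them does not change $\cS^I$. Thus
\begin{equation}\label{shapiro}
\bigoplus_\alpha\Ext^i_{\bG_\alpha(F)}(\pi,\omega)\cong\Ext^i_\HH(\cS^I,(\pi^I)^t).
\end{equation}

Let $\pi=\Std(\phi,\rho)$. The map $\Theta$ intertwines the exchanges of factors on $Z$ and on $Z^a$, up to conjugation by $\kappa$. With respect to the exchange on $Z^a$, the $R$-modules $H_\bullet(\cB_\phi)$ and $H^\bullet(\cB_\phi)$ are dual \cite[\S8.6]{CG}. So $(\pi^I)^t$ is the module $N$ of Proposition \ref{ext}. The algebras $\HH$ and $R$ are finite over Noetherian central subalgebras, and our modules are finitely generated. Hence completion does not change $\Ext$ into $N$. Theorem \ref{main} now identifies (\ref{shapiro}) with $\Ext^i_R(\bigoplus_\tau M_\tau,N)$, and Proposition \ref{ext} proves 1).

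For 2) we use the Fourier--Sato transform from $V_{s^{-1}}$ to its dual space $V_s$, following Evens--Mirkovi\'c \cite{EM}. The vector bundles $Y^{(s^{-1},q)}$ and $Y^{(s,q)}$ over $\cB^s$ are annihilators of each other. So the transform takes $\cL_{s^{-1}}$ to $\cL_s$, up to a shift on each component of $\cB^s$. The annihilator of $V_{\tau^{-1}}$ is $V_\tau^-$. We obtain an isomorphism $R_{s^{-1}}\cong R_s$ which preserves the idempotents of the components of $\cB^s$, and which carries $M_{\tau^{-1}}$ to $\Ext^\bullet_{G^\tau}(\C_{V_\tau^-},\cL_s)$.

Let $\phi$ be generic, so that $N$ is simple. Regard $N$ as an $\HH$-module through $R_{s^{-1}}$. Its weights for the Bernstein subalgebra are then the inverses of those of $\pi^I$. The weights of $(\hat\pi^I)^t$ are the $w_0$-translates of those of $\pi^I$. A simple $\HH$-module is determined by its weights with their multiplicities \cite{EM}. So these two modules differ by the automorphism $*\circ\vartheta=-w_0$, which does not change $\cS^I$. Now 2) follows from (\ref{shapiro}), Theorem \ref{main} at $s^{-1}$, and the last assertion of Proposition \ref{ext}. \qed

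\begin{thebibliography}{BFQ}
\small
\bibitem[At]{At} M. F. Atiyah, Power operations in $K$-theory, Quart. J. Math. Oxford 17 (1966).
\bibitem[BFQ]{BFQ} P. Baum, W. Fulton and G. Quart, Lefschetz--Riemann--Roch and coherent sheaves on singular varieties, Acta Math. 143 (1979).
\bibitem[BSV]{BSV} D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh, Relative Langlands duality, arXiv:2409.04677.
\bibitem[BP1]{BP1} R. Beuzart-Plessis, On distinguished square-integrable representations for Galois pairs and a conjecture of Prasad, Invent. Math. 214 (2018).
\bibitem[BP2]{BP2} R. Beuzart-Plessis, Multiplicities and Plancherel formula for the space of nondegenerate Hermitian matrices, J. Number Theory 230 (2022).
\bibitem[BW]{BW} R. Beuzart-Plessis and C. Wan, A local twisted trace formula for Whittaker induction of coregular symmetric pairs: the geometric side, preprint.
\bibitem[Be]{Be} R. Bezrukavnikov, On two geometric realizations of an affine Hecke algebra, Publ. Math. IH\'ES 123 (2016).
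\bibitem[BM]{BM} R. Bezrukavnikov and I. Mirkovi\'c, Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution, Ann. of Math. 178 (2013).
\bibitem[BR]{BR} R. Bezrukavnikov and S. Riche, Affine braid group actions on derived categories of Springer resolutions, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).
\bibitem[BV]{BV} R. Bezrukavnikov and K. Vilonen, Koszul duality for quasi-split real groups, arXiv:1510.08343.
\bibitem[Br]{Br} P. Broussous, A distinction criterion for Iwahori-spherical representations, preprint.
\bibitem[CG]{CG} N. Chriss and V. Ginzburg, Representation theory and complex geometry, Birkh\"auser, 1997.
\bibitem[DLP]{DLP} C. De Concini, G. Lusztig and C. Procesi, Homology of the zero-set of a nilpotent vector field on a flag manifold, J. Amer. Math. Soc. 1 (1988).
\bibitem[EM]{EM} S. Evens and I. Mirkovi\'c, Fourier transform and the Iwahori--Matsumoto involution, Duke Math. J. 86 (1997).
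\bibitem[FLO]{FLO} B. Feigon, E. Lapid and O. Offen, On representations distinguished by unitary groups, Publ. Math. IH\'ES 115 (2012).
\bibitem[FGT]{FGT} M. Finkelberg, V. Ginzburg and R. Travkin, Lagrangian subvarieties of hyperspherical varieties, Geom. Funct. Anal. (2025).
\bibitem[FW]{FW} M. Franz and A. Weber, Weights in cohomology and the Eilenberg--Moore spectral sequence, Ann. Inst. Fourier 55 (2005).
\bibitem[Ka]{Ka} S. Kato, On the combinatorics of unramified admissible modules, Publ. Res. Inst. Math. Sci. 42 (2006).
\bibitem[KL]{KL} D. Kazhdan and G. Lusztig, Proof of the Deligne--Langlands conjecture for Hecke algebras, Invent. Math. 87 (1987).
\bibitem[Lu1]{Lu1} G. Lusztig, Study of perverse sheaves arising from graded Lie algebras, Adv. Math. 112 (1995).
\bibitem[Lu2]{Lu2} G. Lusztig, A bar operator for involutions in a Coxeter group, Bull. Inst. Math. Acad. Sin. 7 (2012).
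\bibitem[LV]{LV} G. Lusztig and D. Vogan, Hecke algebras and involutions in Weyl groups, Bull. Inst. Math. Acad. Sin. 7 (2012).
\bibitem[LY1]{LY1} G. Lusztig and Z. Yun, A $(-q)$-analogue of weight multiplicities, J. Ramanujan Math. Soc. 28A (2013).
\bibitem[LY2]{LY2} G. Lusztig and Z. Yun, $\Z/m$-graded Lie algebras and perverse sheaves, I, Represent. Theory 21 (2017).
\bibitem[Ma]{Ma} N. Matringe, Distinguished generic representations of $GL(n)$ over $p$-adic fields, Int. Math. Res. Not. (2011).
\bibitem[Pr]{Pr} D. Prasad, A `relative' local Langlands correspondence, arXiv:1512.04347.
\bibitem[Re]{Re} M. Reeder, Isogenies of Hecke algebras and a Langlands correspondence for ramified principal series representations, Represent. Theory 6 (2002).
\bibitem[So]{So} M. Solleveld, Graded Hecke algebras, constructible sheaves and the $p$-adic Kazhdan--Lusztig conjecture, J. Algebra (2025).
\end{thebibliography}

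\end{document}
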